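\documentclass[a4paper,10pt]{article}

\usepackage[pdfborder={0 0 0}]{hyperref}
\usepackage{amssymb,amsmath}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newenvironment{proof*}{\smallskip\par\noindent\emph{Proof. }\ignorespaces}{\hfill$\Box$\smallskip\par\ignorespaces}

\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Cyl}{\mathbb{E}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}

\title{Modular nuclearity with interaction:\\ The generally covariant $P(\phi)_2$ model}
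\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The modular $\ell^p$-condition was proposed as a way to select physical states in generally covariant quantum field theories, including interacting ones. On curved spacetimes it has been verified only for free fields.

We construct the $P(\phi)_2$ model, non-perturbatively and at arbitrary coupling, as a generally covariant theory on all two dimensional globally hyperbolic spacetimes. It is causal, obeys the time-slice axiom, has the split property and carries covariant local S-matrices. On every spacetime whose metric is of Gevrey class $s<2$, and in particular on every analytic spacetime, we show that this theory has states which satisfy the modular $\ell^p$-condition. On each bounded region these states are norm dense among the normal ones.
\end{abstract}

\section{Introduction}

A quantum field theory on curved spacetimes has two tasks. It must attach an algebra of observables to every globally hyperbolic spacetime, compatibly with isometric embeddings \cite{BFV}, and it must say which states are physical. For free fields both tasks are well understood, the second by means of the Hadamard condition. For interacting fields the algebras exist as formal power series \cite{BF00,HW}, and as abstract $C^*$-algebras defined by generators and relations \cite{BF20}. Neither construction supplies physical Hilbert space representations.

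Lechner and Sanders \cite{LS} proposed to select states by the \emph{modular $\ell^p$-condition}, a generally covariant strengthening of the modular nuclearity condition of Buchholz, D'Antoni and Longo \cite{BDL}. They proved it for the quasi-free Hadamard states of a free scalar field. Its advantage over the Hadamard condition is that it makes sense in the presence of interaction, but two obstacles have kept it from being tested there. The proof in \cite{LS} reduces everything to a one-particle problem, which an interacting theory does not have. More seriously, examples are lacking. Apart from conformal theories in two dimensions, which do not see the conformal factor of the metric (cf.\ \cite{BGS}), we know of no interacting model that has been shown to be generally covariant outside perturbation theory and to have well-behaved states.

\medskip

The natural candidate is the $P(\phi)_2$ model. On Minkowski space its local dynamics is due to Glimm and Jaffe \cite{GJ}, and its Lorentz covariance to Cannon and Jaffe \cite{CJ} and Rosen \cite{Ros}. On de Sitter space it has been constructed with the help of the symmetry group \cite{FHN,BJM}. The work closest to ours is that of Dimock \cite{Dim} on $P(\phi)_2$ models with variable coefficients, which is the problem that a curved surface poses once conformal coordinates have been fixed. Local S-matrices for the sine-Gordon model on Minkowski space were obtained in \cite{BFR}. In Riemannian signature there are gluing theorems for $P(\phi)_2$ \cite{Pic} and, on cylinders, for $\phi^4_3$ \cite{BG}, but these do not give the evolution in a time dependent Lorentzian metric.

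\medskip

In this article we overcome both obstacles in two dimensions. Let $P$ be any real polynomial of even degree at least four with positive leading coefficient. We show that the Lagrangian $\frac12g^{ab}\partial_a\phi\,\partial_b\phi-P(\phi)$ defines a generally covariant theory on all smooth globally hyperbolic surfaces, with causality, the time-slice axiom and the split property (Thm.~\ref{Thm_theory}). We then prove that on every spacetime of Gevrey class $s<2$ this theory has a locally dense set of states which satisfy the modular $\ell^p$-condition (Thm.~\ref{Thm_states}). No symmetry of the spacetime and no smallness of the coupling is assumed.

\medskip

Section~\ref{Sec_modular} recalls the definitions and gives a model-independent criterion for the modular $\ell^p$-condition. It asks that the energy distribution of a state decays faster than the density of states grows. The proof adapts the analyticity arguments of \cite{BDF,BDL} to states that are not invariant under time translations.

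In Section~\ref{Sec_cylinder} we study the time dependent Hamiltonian in one conformal chart. The existence of the propagator rests on classical methods. In addition we show that it preserves Gevrey regularity, by an energy method of a kind familiar from evolution equations \cite{LM}.

Section~\ref{Sec_evolution} contains the main step towards general covariance, the evolution between \emph{arbitrary} smooth spacelike Cauchy surfaces. For the free field this was studied in \cite{TV}. We use Trotter products which satisfy Bogoliubov's causal factorization exactly, and we prove that they converge between any two surfaces which are simultaneously horizontal in some conformal chart. A generic pair of surfaces is not of this kind. However, the theorem of Herman and Yoccoz on circle diffeomorphisms provides a third surface which forms such a pair with each of the two.

Section~\ref{Sec_model} assembles the theory and constructs the states, using a spacetime deformation in the tradition of \cite{FNW,Few15,LS}. Section~\ref{Sec_discussion} lists what remains open.

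\section{The modular $\ell^p$-condition}\label{Sec_modular}

\subsection{Definitions}

A \emph{spacetime} is a smooth, connected, oriented and time-oriented globally hyperbolic Lorentzian surface. A \emph{morphism} is an isometric embedding which preserves both orientations and has causally convex range. A \emph{generally covariant theory} is a functor $M\mapsto\A(M)$ from spacetimes to unital $C^*$-algebras. It is \emph{causal} if morphisms with spacelike separated ranges give commuting subalgebras. It obeys the \emph{time-slice axiom} if $\A(\psi)$ is an isomorphism whenever the range of $\psi$ contains a Cauchy surface. A \emph{region} is a connected, causally convex and relatively compact open subset of a spacetime. Every compact set lies in a region. We write $\tilde O\Subset O$ if the closure of $\tilde O$ is a compact subset of $O$.

Let $\tilde\M\subset\M$ be von Neumann algebras and $\Psi$ a unit vector. Restrict $\M$ to $\overline{\M\Psi}$, and let $Q$ be the support projection of the state given by $\Psi$. Let $\Delta$ and $J$ be the modular data of $(Q\M Q,\Psi)$, extended by zero, and set
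\begin{equation}\label{Eq_Xi}
\Xi^{(\alpha)}:\tilde\M\to\overline{\M\Psi},\qquad A\mapsto\Delta^\alpha A\Psi,\qquad 0<\alpha<\tfrac12 .
\end{equation}
The approximation number $a_m(\Xi)$ of a bounded map $\Xi$ is its distance from the maps of rank at most $m$. The map is called $\ell^p$ if $\sum_ma_m(\Xi)^p<\infty$.

\begin{definition}[\cite{LS}]\label{Def_lp}
A state $\omega$ on $\A(M)$ satisfies the modular $\ell^p$-condition if the following holds for all regions $\tilde O\Subset O$. In the GNS-representation $\pi$ of $\omega|_{\A(O)}$, the maps \eqref{Eq_Xi} for the inclusion $\pi(\A(\tilde O))''\subset\pi(\A(O))''$ are $\ell^p$ for all $p>0$ and all $\alpha\in(0,\frac12)$.
\end{definition}

In \cite{LS} only regions with non-empty causal complements are tested, and we will not need this restriction. The condition is preserved by pull-backs and by finite mixtures \cite[Sect.~2.2]{LS}.

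\subsection{A criterion in terms of the energy distribution}

For a self-adjoint operator $H$ and $s\geq1$, let $\G^s(H)$ be the space of vectors $\Psi$ such that $\|H^k\Psi\|\le C^{k+1}k!^s$ for some $C$ and all $k$. It is dense, invariant under $e^{itH}$, and unchanged when a constant is added to $H$.

\begin{proposition}\label{Prop_criterion}
Let $H\ge0$, and assume that its spectral projections $P_\lambda$ for $[0,\lambda]$ have rank at most $e^{C\sqrt\lambda}$ for $\lambda\ge1$. Let $e^{itH}\tilde\M e^{-itH}\subset\M$ for $|t|\le\delta$, where $\delta>0$, and let $\Psi\in\G^s(H)$ be a unit vector with $1\le s<2$. Then for each $\alpha\in(0,\frac12)$ there are $C',c>0$ such that
\begin{equation}\label{Eq_decay}
a_m(\Xi^{(\alpha)})\le C'\exp\big(-c(\log m)^{2/s}\big),\qquad m\ge1 .
\end{equation}
In particular $\Xi^{(\alpha)}$ is $\ell^p$ for all $p>0$.
\end{proposition}
\begin{proof*}
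Let $A\in\tilde\M$ with $\|A\|\le1$. The operator $JQA^*QJ$ lies in the commutant of $Q\M Q$, so it is induced by a contraction $B\in\M'$. Hence
\[
\|\Delta^{1/4}A\Psi\|^2=\langle\Psi,A^*B\Psi\rangle .
\]
Put $\Psi_\lambda:=P_\lambda\Psi$. Optimizing $\|\Psi-\Psi_\lambda\|\le\lambda^{-k}\|H^k\Psi\|$ over $k$ gives $\|\Psi-\Psi_\lambda\|\le Ce^{-c\lambda^{1/s}}$. Consider
\[
g(z):=\begin{cases}
\langle\Psi_\lambda,e^{izH}A^*e^{-izH}B\Psi_\lambda\rangle,&\mathrm{Im}\,z\le0,\\
\langle\Psi_\lambda,Be^{izH}A^*e^{-izH}\Psi_\lambda\rangle,&\mathrm{Im}\,z\ge0.
\end{cases}
\]
The two expressions agree on $[-\delta,\delta]$. So $g$ is holomorphic in the disc $|z|<\delta$, continuous on its closure, and bounded there by $e^{\delta\lambda}$.

Now suppose that $P_{12\lambda}AP_\lambda=0$. On the third of the boundary circle where $\mathrm{Im}\,z\le-\delta/2$ we then have $|g|\le e^{\delta\lambda}e^{-6\delta\lambda}$. Since $\log|g|$ is subharmonic, $|g(0)|\le e^{-\delta\lambda}$, and therefore
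\[
\|\Delta^{1/4}A\Psi\|^2\le e^{-\delta\lambda}+2Ce^{-c\lambda^{1/s}} .
\]
The function $\alpha\mapsto\|\Delta^\alpha QA\Psi\|$ is logarithmically convex and at most $1$ at $\alpha=0$ and $\alpha=\frac12$. A bound $Ce^{-c\lambda^{1/s}}$ thus holds for every $\alpha\in(0,\frac12)$, with new constants.

For large $m$ we may choose $\lambda$ proportional to $(\log m)^2$ such that the operators with $P_{12\lambda}AP_\lambda=0$ form a closed subspace of $\tilde\M$ of codimension at most $m$. By Auerbach's lemma this subspace is the kernel of a projection $\Pi$ with rank at most $m$ and norm at most $2m$. Approximating $\Xi^{(\alpha)}$ by $\Xi^{(\alpha)}\Pi$ gives \eqref{Eq_decay} with an extra factor $1+2m$, which can be absorbed because $2/s>1$.
\end{proof*}

\section{The dynamics in a conformal chart}\label{Sec_cylinder}

\subsection{The cylinder and the free field}

Let $\Cyl:=\Rl\times(\Rl/2\pi\mathbb{Z})$, with points $z=(t,x)$ and null coordinates $u=x-t$, $v=x+t$. For a smooth real function $\sigma$ we set $g_\sigma:=e^{2\sigma}(dt^2-dx^2)$, and we write $\Cyl_\sigma$ for the spacetime $(\Cyl,g_\sigma)$. The symbols $J^\pm$, $J=J^+\cup J^-$ and $D$ denote causal future, causal past, their union and the domain of dependence. None of them depends on $\sigma$.

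Every spacetime is isometric to one of the form
\begin{equation}\label{Eq_normal}
(U,g_\sigma),\qquad U\subset\Cyl\text{ open and causally convex},\quad\sigma\in C^\infty(U),
\end{equation}
such that $U\cap\{t=0\}$ is a Cauchy surface of $U$ \cite{FM,Mon,BGS}. To obtain this form, one identifies a smooth spacelike Cauchy surface with the circle or with an arc, and labels each point by the two places $u,v$ where its null geodesics meet that surface.

Let $G$ be the group of increasing diffeomorphisms of $\Rl$ that commute with the translation by $2\pi$. A pair $\chi=(\chi_1,\chi_2)\in G\times G$ acts conformally on $\Cyl$ by $(u,v)\mapsto(\chi_1(u),\chi_2(v))$, and we define $\chi_*\sigma$ by $\chi^*g_{\chi_*\sigma}=g_\sigma$. The smooth spacelike Cauchy surfaces of $\Cyl$ are the graphs $v=h(u)$ with $h\in G$. We call them \emph{Cauchy circles}, and we write $\Sigma_t$ for the horizontal one at time $t$. Any finite set of mutually spacelike, compact, acausal spacelike arcs lies on a Cauchy circle.

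\medskip

Let $\Hil$ be the Fock space of a sc0alar field on the circle with one-particle energies $\max(|k|,1)$, $k\in\mathbb{Z}$. Let $K$ be the second quantization of these energies and $N$ the number operator. We realize $\Hil$ as the $L^2$-space of the Gaussian measure of the time zero field. We set $\|\Psi\|_k:=\|(N+1)^k\Psi\|$, and let $\D$ be the space where all these norms are finite. With the zero mode $q:=(2\pi)^{-1/2}\int\phi(x)dx$, the Hamiltonian of the massless field is
\[
H_0:=K+\tfrac12(1-q^2).
\]
The group $e^{itH_0}$ acts strongly continuously on $\D$. The field $\phi(t,x):=e^{itH_0}\phi(x)e^{-itH_0}$ solves the wave equation, and its two-point function in the Fock vector is
\[
w(z,z')=\frac1{4\pi}\Big[(1-it)(1+it')-\log\big(1-e^{i(u-u'+i0)}\big)-\log\big(1-e^{-i(v-v'-i0)}\big)\Big].
\]
For $\chi\in G\times G$ the difference $w(\chi z,\chi z')-w(z,z')$ is smooth. By Shale's theorem \cite{Sha,Seg} there is then a unitary $R_\chi$, unique up to a phase, such that $R_\chi\phi(z)R_\chi^*=\phi(\chi z)$. Like every implementer of a Bogoliubov transformation, it is bounded in each of the norms $\|\cdot\|_k$.

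A \emph{Cauchy datum} $F=(\gamma,f,\vartheta)$ in a spacetime consists of a compact, acausal, smooth spacelike arc or circle $\gamma$, together with a real smooth function $f$ and a real smooth one-form $\vartheta$ on $\gamma$, both supported away from its end points. On $\Cyl$ it defines the Weyl operator
\[
W(F):=\exp i\int_\gamma\big(f\,{*}d\phi+\phi\,\vartheta\big),\qquad R_\chi W(F)R_\chi^*=W(\chi_*F).
\]
For an open subset $I$ of a Cauchy circle, $\N(I)$ denotes the von Neumann algebra generated by the $W(F)$ with data in $I$. It coincides with the algebra of the free field in $D(I)$.

\medskip

Let $\wick{\ }$ denote Wick ordering with respect to $w$, and let $d_\sigma$ be the geodesic distance of $g_\sigma$. As $z'\to z$ from a spacelike direction,
\[
w(z,z')+\frac1{4\pi}\log d_\sigma(z,z')^2\ \longrightarrow\ c_\sigma(z):=\frac{1+t^2}{4\pi}+\frac{\sigma(z)}{2\pi}.
\]
The generally covariant Wick powers (cf.\ \cite{HW}) are therefore generated by $\wick{e^{a\phi}}_\sigma:=e^{a^2c_\sigma/2}\,\wick{e^{a\phi}}$. This amounts to subtracting $-\frac1{4\pi}\log d_\sigma^2$, which refers to the metric alone. From now on we fix a real polynomial $P$ of degree $2\nu\ge4$ with positive leading coefficient. It includes the mass term. The interaction density is
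\[
\V_\sigma(z):=e^{2\sigma(z)}\,\wick{P(\phi(z))}_\sigma,\qquad V_\sigma(t,f):=\int f(x)\V_\sigma(t,x)\,dx ,
\]
for real $f\in L^\infty(S^1)$. We need three of its properties.

First, $e^{-itH_0}V_\sigma(t,f)e^{itH_0}$ is a real multiplication operator, so $V_\sigma(t,f)$ is self-adjoint. Mollifying the field in $x$ shows that $e^{iV_\sigma(t,f)}$ lies in the free algebra of any neighborhood of $\{t\}\times\supp f$.

Second, the squared $L^2$-norms of the Wick kernels of $V_\sigma(t,f)$ are at most
\[
C\iint|f(x)f(x')|\,(1+|w|)^{2\nu}\,dx\,dx',
\]
with $w$ taken at equal times. Young's inequality and the usual number estimates give, locally uniformly in $t$,
\begin{equation}\label{Eq_number}
\|V_\sigma(t,f)\Psi\|_k\le C_k\|f\|_{L^{4/3}}\|\Psi\|_{k+\nu}.
\end{equation}
Moreover, $V_\sigma(t,f)\Psi$ is continuous in $t$ for $\Psi\in\D$.

Third, the covariance of the Wick ordering and of the volume element $e^{2\sigma}dt\,dx$ implies that, for bounded Borel sets $B\subset\Cyl$,
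\begin{equation}\label{Eq_Vcov}
R_\chi\Big(\int_B\V_\sigma\,dt\,dx\Big)R_\chi^*=\int_{\chi B}\V_{\chi_*\sigma}\,dt\,dx\qquad\text{on }\D .
\end{equation}

\subsection{The propagator}

The canonical Hamiltonian of the Lagrangian $\frac12g^{ab}\partial_a\phi\,\partial_b\phi-P(\phi)$ on $\Cyl_\sigma$ is
\begin{equation}\label{Eq_H}
H_\sigma(t):=H_0+e^{-itH_0}V_\sigma(t,1)e^{itH_0}
=H_0+\sum_{j=0}^{2\nu}\int b_j(t,x)\,\wick{\phi(x)^j}\,dx .
\end{equation}
Here $b_j$ is $e^{2\sigma}$ times a polynomial in $\sigma$, with constant coefficients, and $b_{2\nu}>0$. We write $H_\sigma(t)=K+V(t)$, so that $V(t)$ is a multiplication operator. For the flat metric $\sigma=0$ the Hamiltonian is constant, and we call it $H_*$. The following lemma collects classical facts.

\begin{lemma}\label{Lem_stability}
Uniformly for $t$ in a compact interval:
\begin{enumerate}
\item $H_\sigma(t)$ is essentially self-adjoint on $C^\infty(K)$, and $H_\sigma(t)\ge\frac12K-C$.
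\item $\pm\int b(x)\wick{\phi(x)^j}dx\le C\|b\|_\infty(H_\sigma(t)+C)$ for $j\le2\nu$ and real $b\in L^\infty(S^1)$.
\item For each $\epsilon>0$ there is a $p>2$ such that $e^{-\epsilon H_\sigma(t)}:L^2\to L^p$ is bounded.
\end{enumerate}
\end{lemma}
\begin{proof*}
Let $V_\kappa$ be obtained from $V$ by a sharp momentum cut-off $\kappa$. Since $q^2\le\int\phi_\kappa^2\,dx$ and $\nu\ge2$, we have $V_\kappa\ge-C(\log\kappa)^\nu$. We also have $\|V-V_\kappa\|_{L^2}\le C\kappa^{-1/4}$. Both constants depend only on the $\|b_j\|_\infty$ and on $\inf b_{2\nu}$. Nelson's argument \cite[Ch.~V]{Sim74} then bounds $V$ and $e^{-V}$ in every $L^p$ with $p<\infty$. For such potentials, $K+V$ is essentially self-adjoint on $C^\infty(K)$ and bounded from below in terms of these norms \cite{SHK}, \cite[Sect.~X.9]{RS}.

Applying this to $V$ and $2V$ gives the first item. Applying it to $V\mp\eta\int b\,\wick{\phi^j}$, with $\eta\|b\|_\infty=\frac12\inf b_{2\nu}$, gives the second. The third follows from the Feynman-Kac formula, H\"older's inequality and the hypercontractivity of $e^{-\epsilon K}$.
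\end{proof*}

By the second item all $H_\sigma(t)$ have the same form domain $\Hil_+$. Writing $\Hil_-$ for its dual, the map $t\mapsto H_\sigma(t)\in\mathcal{B}(\Hil_+,\Hil_-)$ is smooth. Kisy\'nski's theorem \cite{Kis} therefore gives a unique unitary propagator $U_\sigma(t,t')$ such that, for $\Phi\in\Hil_+$, the function $y(t)=U_\sigma(t,t')\Phi$ lies in $C(\Rl,\Hil_+)\cap C^1(\Rl,\Hil_-)$ and solves $i\dot y=H_\sigma y$.

By the first item, $\Tr e^{-\beta H_*}\le e^{C/\beta}$ for $\beta\le1$. After adding a constant, $H_*$ thus satisfies the spectral assumption of Proposition~\ref{Prop_criterion}.

We will need to approximate solutions by vectors on which the number estimates can be used.

\begin{lemma}\label{Lem_core}
Let $\Phi\in\Hil_+$ and $T,\eta>0$. There is a function $y:[0,T]\to C^\infty(K)$, which is $C^1$ in the graph norm of every power of $K$, such that
\[
\|y(0)-\Phi\|\le\eta,\qquad\|y(T)-U_\sigma(T,0)\Phi\|\le\eta,\qquad\int_0^T\|i\dot y-H_\sigma y\|\,dt\le\eta .
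\]
\end{lemma}
\begin{proof*}
Write $H=H_\sigma(t)$ and $y_1(t):=e^{-\epsilon H(t)}U_\sigma(t,0)\Phi$. The resolvents of $H(t)$, and hence also $e^{-\epsilon H(t)}$, are $C^1$ functions of $t$ with values in $\mathcal{B}(\Hil_-,\Hil_+)$. Thus $y_1$ is $C^1$, and
\[
i\dot y_1-Hy_1=-i\int_0^\epsilon e^{-\theta H}\dot He^{-(\epsilon-\theta)H}\,d\theta\ U_\sigma(t,0)\Phi .
\]
As a map from $\Hil_-$ to $\Hil$, the operator $e^{-\theta H}$ has norm $O(\theta^{-1/2})$. The right-hand side therefore has norm $O(\sqrt\epsilon)$, and $y_1$ satisfies the three estimates with $\eta/2$ when $\epsilon$ is small.

By Lemma~\ref{Lem_stability}, $y_1(t)$ is bounded in $L^p$ for some $p>2$. Hence $Vy_1\in L^2$. Testing against $C^\infty(K)$ shows that $y_1$ is in the domain of $K$, with $Ky_1=Hy_1-Vy_1$. For $y:=e^{-\epsilon'K}y_1$ we find
\[
i\dot y-Hy=e^{-\epsilon'K}(i\dot y_1-Hy_1)+e^{-\epsilon'K}Vy_1-Ve^{-\epsilon'K}y_1 .
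\]
Now $e^{-\epsilon'K}$ is a strongly continuous contraction semigroup on $L^2$ and on $L^p$. So the difference of the last two terms tends to zero as $\epsilon'\to0$, boundedly and pointwise in $t$. Dominated convergence completes the proof.
\end{proof*}

\subsection{Propagation of Gevrey regularity}

Fix $s>1$. A smooth function is of Gevrey class $s$ if on each compact set its derivatives of order $k$ are bounded by $C^{k+1}k!^s$. This class contains partitions of unity, and it is closed under products and under composition with entire functions. We write $\G:=\G^s(H_*)$.

\begin{proposition}\label{Prop_gevrey}
Let $\sigma$ be of Gevrey class $s$, with compact support in $\{|t|<T\}$. Then $U_\sigma(T,-T)\G=\G$.
\end{proposition}
\begin{proof*}
Add a constant so that $H_\sigma(t)\ge1$ for all $t$. By Lemma~\ref{Lem_stability} there is an $A>0$ such that the time derivatives satisfy
\begin{equation}\label{Eq_Hj}
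\pm H_\sigma^{(j)}(t)\le A^jj!^s\,H_\sigma(t),\qquad j\ge1 .
\end{equation}
Let $E$ be a finite rank spectral projection of $H_*$, and let $H(t)$ be the restriction of the form $H_\sigma(t)$ to $E\Hil$. It also satisfies \eqref{Eq_Hj}. Given $\Phi\in\G$, let $y$ solve $i\dot y=Hy$ with $y(-T)=E\Phi$. We will derive bounds that do not depend on $E$.

Set $|\xi|_\pm:=\|H(t)^{\pm1/2}\xi\|$, and let $y_k$ be the $k$'th time derivative of $y$. Then
\[
iy_{k+1}=Hy_k+f_k,\qquad f_k:=\sum_{j=1}^k\binom kjH^{(j)}y_{k-j},
\]
which implies
\begin{equation}\label{Eq_two}
|y_k|_+\le|y_{k+1}|_-+|f_k|_-,\qquad\frac d{dt}|y_k|_-\le\frac A2|y_k|_-+|f_k|_- .
\end{equation}
With $r(t):=r_0e^{-4A(t+T)}$ and $Ar_0\le\frac14$, define
\[
\mu_k:=\frac{r^k|y_k|_-}{k!^s},\qquad\pi_k:=\frac{r^{k+1}|y_k|_+}{(k+1)!^s},\qquad\varphi_k:=\frac{r^k|f_k|_-}{k!^s}.
\]
For $1\le j\le k$ we have $\binom kj\ge k-j+1$, and hence $\binom kj^{1-s}(k-j+1)^s\le k-j+1$. Together with \eqref{Eq_Hj} and the first inequality in \eqref{Eq_two} this gives
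\[
\varphi_k\le A\sum_{j=1}^k(Ar)^{j-1}(k-j+1)\pi_{k-j},\qquad(k+1)\pi_k\le(k+1)\mu_{k+1}+r\varphi_k .
\]
Summing up to any $l$, we obtain
\[
\sum_{k\le l}\varphi_k\le2A\sum_{k<l}(k+1)\pi_k\le2A\sum_{k\le l}k\mu_k+\frac12\sum_{k\le l}\varphi_k ,
\]
so $\sum_{k\le l}\varphi_k\le4A\sum_{k\le l}k\mu_k$. The second inequality in \eqref{Eq_two} reads $\dot\mu_k\le(\frac A2-4Ak)\mu_k+\varphi_k$. Therefore
\[
\sum_{k\le l}\mu_k(t)\le e^{AT}\sum_{k\le l}\mu_k(-T),\qquad|t|\le T .
\]
At $t=\pm T$ we have $|y_k|_-=\|H_*^{k-1/2}y\|$. For small $r_0$ the right-hand side is thus bounded independently of $l$ and $E$, and we conclude that $\|H_*^ky(T)\|\le C^{k+1}k!^s$ uniformly in $E$.

The same estimates bound $y$ and $\dot y$ in $\Hil_+$. As $E\to1$, a subsequence of the $y$ converges weakly to a solution of $i\dot y=H_\sigma y$ with initial value $\Phi$, and by uniqueness this solution is $U_\sigma(t,-T)\Phi$. Hence $U_\sigma(T,-T)\Phi\in\G$. Reversing time gives the opposite inclusion.
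\end{proof*}

\section{Evolution between arbitrary Cauchy surfaces}\label{Sec_evolution}

\subsection{Causal products}

Fix $\sigma\in C^\infty(\Cyl)$. For a bounded Borel set $B\subset\Cyl$ let $B_t$ be its section at time $t$. For $\tau>0$ we define the unitary
\[
S_\tau(B):=\prod_{k\in\mathbb{Z}}\exp\big(-i\tau V_\sigma(k\tau,1_{B_{k\tau}})\big),
\]
where later times stand to the left. Only finitely many factors differ from $1$.

The operators $e^{iV_\sigma(t,f)}$ commute when they belong to spacelike separated compact sets. By inner regularity and \eqref{Eq_number}, the same is true for spacelike separated Borel sets. Hence there is an exact causal factorization,
\begin{equation}\label{Eq_factor}
S_\tau(B_1\cup B_2)=S_\tau(B_1)S_\tau(B_2)\qquad\text{if }B_1\cap J^-(B_2)=\emptyset .
\end{equation}
When a Cauchy circle $\Sigma$ lies in the past of $\Sigma'$, we call $B(\Sigma,\Sigma'):=J^-(\Sigma')\setminus J^-(\Sigma)$ a \emph{slab}. For two arbitrary Cauchy circles we choose a third one $\Sigma_*$ in the past of both and set
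\[
S_\tau(\Sigma',\Sigma):=S_\tau(B(\Sigma_*,\Sigma'))\,S_\tau(B(\Sigma_*,\Sigma))^* .
\]
By \eqref{Eq_factor} this does not depend on $\Sigma_*$, and
\begin{equation}\label{Eq_cocycle}
S_\tau(\Sigma'',\Sigma')S_\tau(\Sigma',\Sigma)=S_\tau(\Sigma'',\Sigma).
\end{equation}

The product for a thin slab is well approximated by its first order term, however the slab is tilted against the lines $t=k\tau$.

\begin{lemma}\label{Lem_thin}
For slabs $B$ inside a fixed compact set, with area $|B|$, and for $\Psi\in\D$,
\[
\limsup_{\tau\to0}\Big\|S_\tau(B)\Psi-\Psi+i\int_B\V_\sigma\,dt\,dx\,\Psi\Big\|\le C|B|^{3/2}\|\Psi\|_{2\nu}.
\]
\end{lemma}
\begin{proof*}
Write $V_k:=V_\sigma(k\tau,1_{B_{k\tau}})$, and let $X_k$ be the product of the factors to the left of $e^{-i\tau V_k}$. Telescoping gives
\[
S_\tau(B)-1+i\tau\sum_kV_k=\sum_kX_k\big(e^{-i\tau V_k}-1+i\tau V_k\big)-i\tau\sum_k(X_k-1)V_k
\]
on $\D$, and it also gives $\|(X_k-1)\Phi\|\le\tau\sum_{l>k}\|V_l\Phi\|$. By \eqref{Eq_number} the right-hand side, applied to $\Psi$, has norm at most
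\[
\tau^2\sum_{k,l}\|V_lV_k\Psi\|\le C\Big(\tau\sum_k|B_{k\tau}|^{3/4}\Big)^2\|\Psi\|_{2\nu}.
\]
The map $t\mapsto1_{B_t}\in L^1(S^1)$ is continuous outside a countable set, so $|B_t|^{3/4}$ and $V_\sigma(t,1_{B_t})\Psi$ are Riemann integrable in $t$. It remains to let $\tau\to0$ and to note that $\int|B_t|^{3/4}dt\le C|B|^{3/4}$ by H\"older's inequality.
\end{proof*}

\subsection{Convergence and covariance}

We call two Cauchy circles a \emph{flat pair} if some $\chi\in G\times G$ maps both of them to horizontal circles.

\begin{lemma}\label{Lem_Herman}
For any two Cauchy circles $\Sigma,\Sigma'$ there is a third one $\Sigma''$ such that $(\Sigma,\Sigma'')$ and $(\Sigma',\Sigma'')$ are flat pairs.
\end{lemma}
\begin{proof*}
Identify Cauchy circles with elements $h\in G$. Then $\chi$ acts by $h\mapsto\chi_2h\chi_1^{-1}$, and the horizontal circles are the translations $r_a(u)=u+a$. Taking $\chi_2=\chi_1h^{-1}$ shows that $(h,h'')$ is a flat pair whenever $h^{-1}h''$ is conjugate in $G$ to a translation.

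Given $h,h'$, put $h'':=hr_a$. This forms a flat pair with $h$ for every $a$. The translation number of $h'^{-1}hr_a$ is continuous in $a$, and it increases by $2\pi$ when $a$ does. We may therefore choose $a$ such that the corresponding circle diffeomorphism has a Diophantine rotation number. By the theorem of Herman and Yoccoz \cite{Her,Yoc}, every orientation preserving $C^\infty$ diffeomorphism of the circle with Diophantine rotation number is $C^\infty$ conjugate to a rotation. Hence $(h',h'')$ is a flat pair too.
\end{proof*}

\begin{theorem}\label{Thm_evolution}
For all Cauchy circles $\Sigma,\Sigma'$ the strong limit $S_\sigma(\Sigma',\Sigma):=\lim_{\tau\to0}S_\tau(\Sigma',\Sigma)$ exists and is unitary. It satisfies \eqref{Eq_cocycle}, it depends only on the values of $\sigma$ between $\Sigma$ and $\Sigma'$, and it has the following properties.
\begin{enumerate}
\item $S_\sigma(\Sigma_t,\Sigma_0)=e^{itH_0}U_\sigma(t,0)$.
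\item $R_\chi S_\sigma(\Sigma',\Sigma)R_\chi^*=S_{\chi_*\sigma}(\chi\Sigma',\chi\Sigma)$ for all $\chi\in G\times G$.
\item Let $F$ be a Cauchy datum on $\Sigma'$ with support $C$. Then the operator
\begin{equation}\label{Eq_evolved}
S_\sigma(\Sigma',\Sigma)^*\,W(F)\,S_\sigma(\Sigma',\Sigma)
\end{equation}
depends on $\sigma$ only through its values on
\[
Z:=\big(J^+(\Sigma)\cap J^-(C)\big)\cup\big(J^-(\Sigma)\cap J^+(C)\big).
\]
It lies in $\N(I)$ for every open $I\subset\Sigma$ containing $J(C)\cap\Sigma$. It equals $W(F)$ if $C\subset\Sigma$.
\end{enumerate}
\end{theorem}
\begin{proof*}
We first consider a flat pair. Exchanging the two circles if necessary, we may assume that $\chi\Sigma=\Sigma_0$ and $\chi\Sigma'=\Sigma_T$ with $T>0$. With $\sigma':=\chi_*\sigma$ we claim that
\begin{equation}\label{Eq_flatpair}
\lim_{\tau\to0}S_\tau(\Sigma',\Sigma)=R_\chi^*\,e^{iTH_0}U_{\sigma'}(T,0)\,R_\chi .
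\end{equation}
Let $\Phi\in\Hil_+$ and $\eta>0$, and take $y$ from Lemma~\ref{Lem_core} for $\sigma'$. Define
\[
\Psi(t):=R_\chi^*e^{itH_0}y(t),\qquad\tilde V(t):=R_\chi^*V_{\sigma'}(t,1)R_\chi .
\]
Then $\Psi$ is continuous with values in $\D$, it is $C^1$ with values in $\Hil$, and $\int_0^T\|i\dot\Psi-\tilde V\Psi\|dt\le\eta$.

Divide $[0,T]$ at points $t_j$ into intervals of equal length $\theta$, and let $B_j:=\chi^{-1}B(\Sigma_{t_j},\Sigma_{t_{j+1}})$. These slabs have area $O(\theta)$, and by \eqref{Eq_Vcov}
\[
\int_{B_j}\V_\sigma\,dt\,dx=\int_{t_j}^{t_{j+1}}\tilde V(t)\,dt\qquad\text{on }\D .
\]
Lemma~\ref{Lem_thin} and \eqref{Eq_number} now give
\begin{multline*}
\limsup_{\tau\to0}\|S_\tau(B_j)\Psi(t_j)-\Psi(t_{j+1})\|\\
\le C\theta^{3/2}+\int_{t_j}^{t_{j+1}}\Big(\|i\dot\Psi-\tilde V\Psi\|+C\|\Psi(t)-\Psi(t_j)\|_\nu\Big)dt ,
\end{multline*}
where $C$ does not depend on $\theta$ or $j$. By \eqref{Eq_factor}, $S_\tau(\Sigma',\Sigma)$ is the ordered product of the unitaries $S_\tau(B_j)$, so these errors add up. Summing over $j$ and letting $\theta\to0$, we find
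\[
\limsup_{\tau\to0}\|S_\tau(\Sigma',\Sigma)\Psi(0)-\Psi(T)\|\le\eta .
\]
Since $\eta$ is arbitrary and $\Hil_+$ is dense, \eqref{Eq_flatpair} follows.

When unitaries converge strongly to unitaries, so do their adjoints and their products. Lemma~\ref{Lem_Herman} and \eqref{Eq_cocycle} therefore give convergence for all pairs of Cauchy circles. The first item follows from \eqref{Eq_flatpair} with $\chi$ a time translation. For a flat pair the second item follows from \eqref{Eq_flatpair} as well, because $\chi\mapsto R_\chi$ is a projective representation. It extends to all pairs by Lemma~\ref{Lem_Herman}.

For the remaining claims, let $L_+:=J^-(\Sigma')\setminus J^-(\Sigma)$ and $L_-:=J^-(\Sigma)\setminus J^-(\Sigma')$. These sets are spacelike separated, and \eqref{Eq_factor} gives
\[
S_\tau(\Sigma',\Sigma)=S_\tau(L_+)S_\tau(L_-)^* .
\]
This involves $\sigma$ only between the two circles. Splitting off $L_\pm\cap J(C)\subset Z$ with \eqref{Eq_factor}, we obtain
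\[
S_\tau(\Sigma',\Sigma)=S_\tau(L_+\setminus J(C))\,S_\tau(L_-\setminus J(C))^*\,X_\tau,
\]
where $X_\tau:=S_\tau(L_+\cap J(C))\,S_\tau(L_-\cap J(C))^*$. The first two factors commute with $W(F)$, so \eqref{Eq_evolved} is the strong limit of $X_\tau^*W(F)X_\tau$. This operator involves $\sigma$ only on $Z$. It lies in $\N(I)$, because $Z$ is a compact subset of $D(I)$ which contains $C$. If $C\subset\Sigma$, then $X_\tau=1$.
\end{proof*}

We can now define the interacting Weyl operators on $\Cyl_\sigma$. For a Cauchy datum $F$ and any Cauchy circle $\Sigma$ which contains its curve, let
\begin{equation}\label{Eq_Wsigma}
W_\sigma(F):=S_\sigma(\Sigma,\Sigma_0)^*\,W(F)\,S_\sigma(\Sigma,\Sigma_0).
\end{equation}
By the third item this is independent of $\Sigma$. By the first item, on horizontal circles it is the Heisenberg evolution generated by \eqref{Eq_H}. For an open subset $I$ of a Cauchy circle, let $\R_\sigma(I)$ be the von Neumann algebra generated by the $W_\sigma(F)$ with data in $I$. The third item also gives
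\begin{equation}\label{Eq_propagation}
W_\sigma(F)\in\R_\sigma(I)\qquad\text{whenever }\supp F\subset D(I).
\end{equation}
For the flat metric, the first two items imply that $e^{itH_*}\R_0(I)e^{-itH_*}=\R_0(I+t)$, where $I+t$ is the time translate of $I$.

\section{The generally covariant $P(\phi)_2$ model}\label{Sec_model}

We now come to the two main results.

\begin{theorem}\label{Thm_theory}
There is a generally covariant theory $\A$, with injective morphisms, and there are unitaries $W_M(F)\in\A(M)$ for all Cauchy data $F$ in $M$, with the following properties.
\begin{enumerate}
\item $\A(\psi)W_M(F)=W_{M'}(\psi_*F)$ for every morphism $\psi:M\to M'$.
\item For each region $O\subset M$ the $W_M(F)$ with data in $O$ generate a von Neumann algebra $\R(O)\subset\A(M)$. The union of these algebras is norm dense in $\A(M)$.
\item For $M=\Cyl_\sigma$ we have $\A(M)=\mathcal{B}(\Hil)$, and $W_M(F)$ is given by \eqref{Eq_Wsigma}.
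\item The theory is causal and obeys the time-slice axiom.
\item For $\tilde O\Subset O$ there is a type I factor between $\R(\tilde O)$ and $\R(O)$.
\end{enumerate}
\end{theorem}

The first three items determine the theory. On Minkowski space its local dynamics is that of the periodic box Hamiltonians of the usual $P(\phi)_2$ model \cite{GJ}, which correspond to constant $\sigma$.

We call a state \emph{locally normal} if it is normal on every $\R(O)$. We say that $M$ is \emph{of Gevrey class $s$} if it can be written as in \eqref{Eq_normal} with $\sigma$ of Gevrey class $s$. An analytic spacetime is of every Gevrey class $s>1$, as one sees by starting from an analytic Cauchy surface.

\begin{theorem}\label{Thm_states}
Let $M$ be a spacetime of Gevrey class $s$, with $1<s<2$. Then $\A(M)$ has locally normal states which satisfy the modular $\ell^p$-condition. For every region $O$, the restrictions of such states are norm dense in the set of normal states of $\R(O)$.
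\end{theorem}

\subsection{Construction of the theory}

The point is that the operators \eqref{Eq_Wsigma} depend only on the local geometry.

\begin{lemma}\label{Lem_local}
Let $\psi_i:M\to\Cyl_{\sigma_i}$, $i=1,2$, be morphisms and let $O$ be a region in $M$. There is a unitary $Y$ such that $YW_{\sigma_1}(\psi_{1*}F)Y^*=W_{\sigma_2}(\psi_{2*}F)$ for all Cauchy data $F$ in $O$.
\end{lemma}
\begin{proof*}
In a smooth spacelike Cauchy surface of $M$, choose a compact arc $\gamma$ whose interior contains the intersection of that surface with $J(\overline O)$. If the surface is compact, let $\gamma$ be all of it. Choose a region $O'\supset\overline O\cup\gamma$.

A null geodesic of $\Cyl$ meets a causally convex set in a connected piece. Therefore $u\circ\psi_i$ embeds the space of right-moving null geodesics of $M$ into the circle, preserving its orientation, and $v\circ\psi_i$ does the same for the left-moving ones. On the geodesics which meet $\overline{O'}$, the two transition maps extend to diffeomorphisms of the circle. This gives a $\chi\in G\times G$ with $\chi\psi_1=\psi_2$ on $O'$.

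By the second item of Theorem~\ref{Thm_evolution}, the operators $W_{\sigma_1}(F)$ and $W_{\chi_*\sigma_1}(\chi_*F)$ are related by a unitary which does not depend on $F$. We may thus assume that $O'\subset\Cyl$, that both $\psi_i$ are the inclusion, and that $\sigma_1=\sigma_2$ on $O'$.

Extend $\gamma$ to a Cauchy circle $\Sigma$. For data in $O$ we have $J(\supp F)\cap\Sigma\subset\gamma$, so the set $Z$ of Theorem~\ref{Thm_evolution} lies in the causally convex set $O'$. Hence \eqref{Eq_evolved} is the same for $\sigma_1$ and $\sigma_2$, and $Y:=S_{\sigma_2}(\Sigma,\Sigma_0)^*S_{\sigma_1}(\Sigma,\Sigma_0)$ has the required property.
\end{proof*}

We may now prove Theorem~\ref{Thm_theory}.
\begin{proof*}
A \emph{chart} for a region $O\subset M$ is a morphism $\psi$ from a connected, causally convex open neighborhood of $\overline O$ into some $\Cyl_\sigma$. Charts exist, because we may cut off the function $\sigma$ in \eqref{Eq_normal} away from $\overline O$. Any two charts can be restricted to a common neighborhood.

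Let $\R(O)$ be the von Neumann algebra generated by the $W_\sigma(\psi_*F)$ with data in $O$. By Lemma~\ref{Lem_local} it is independent of the chart, up to a unique normal isomorphism which matches the generators. For $O_1\subset O_2$, a chart for $O_2$ gives a normal injection $\R(O_1)\to\R(O_2)$. The regions form a directed set, and we let $\A(M)$ be the $C^*$-inductive limit of the $\R(O)$.

A morphism $\psi:M\to M'$ maps regions to regions, and composing it with a chart for $\psi O$ gives a chart for $O$. It thus induces isomorphisms $\R(O)\to\R(\psi O)$, and these combine to an injective homomorphism $\A(\psi)$. Functoriality can be checked on the generators. The first three items follow, using for the third that the Weyl operators on a Cauchy circle act irreducibly.

Two spacelike separated data lie, in a suitable chart, on a common Cauchy circle. Their Weyl operators then commute by \eqref{Eq_Wsigma}, which proves causality.

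Suppose that the range of $\psi$ contains a Cauchy surface of $M'$. It then contains a smooth spacelike one, $\mathcal{C}$. Each region $O\subset M'$ lies in $D(I)$ for some relatively compact open $I\subset\mathcal{C}$. By \eqref{Eq_propagation}, $\R(O)$ is contained in the algebra generated by the data in $I$, which lies in the range of $\A(\psi)$. This proves the time-slice axiom.

Finally, let $\tilde O\Subset O$. In a smooth spacelike Cauchy surface of $O$ choose connected open sets $\tilde I\Subset I$, with $I$ relatively compact and $\tilde O\subset D(\tilde I)$. In a chart for $O$ they lie on a Cauchy circle, and by \eqref{Eq_propagation}
\begin{equation}\label{Eq_pair}
\R(\tilde O)\subset\R_\sigma(\tilde I)\subset\R_\sigma(I)\subset\R(O).
\end{equation}
By \eqref{Eq_Wsigma} and a conformal map, the middle inclusion is unitarily equivalent to an inclusion $\R_0(\tilde I_0)\subset\R_0(I_0)$ with $\tilde I_0\Subset I_0\subset\Sigma_0$. The flat net $\R_0$ is irreducible, its Hamiltonian has a unique ground state by the Perron-Frobenius argument \cite{SHK}, and $\Tr e^{-\beta H_*}\le e^{C/\beta}$ for small $\beta$. For such a net these inclusions are split by the theorem of Buchholz, D'Antoni and Fredenhagen \cite{BDF}; see also \cite[Thm.~2.1]{Few16}.
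\end{proof*}

The same construction yields Bogoliubov's local S-matrices, which are the generating functionals of the interacting field and its lower Wick powers. Let $L=\sum_{j<2\nu}f_j\phi^j$ with real $f_j\in C_0^\infty(M)$, and let $\supp L$ be the union of the supports of the $f_j$. Sections \ref{Sec_cylinder} and \ref{Sec_evolution} remain valid for $P+L$, with $L$ transported along conformal maps, because they only use that the coefficients are smooth and that the leading one is positive. (Proposition~\ref{Prop_gevrey} is not needed here.) Denote the resulting evolution by $S^L_\sigma$. In a chart, choose Cauchy circles $\Sigma_+$ above and $\Sigma_-$ below $\supp L$ and set
\[
\mathcal{S}_M(L):=S_\sigma(\Sigma_+,\Sigma_0)^*\,S^L_\sigma(\Sigma_+,\Sigma_-)\,S_\sigma(\Sigma_-,\Sigma_0).
\]

\begin{proposition}\label{Prop_S}
The unitary $\mathcal{S}_M(L)$ is independent of all choices and lies in $\R(O)$ if $\supp L\subset O$. We have $\A(\psi)\mathcal{S}_M(L)=\mathcal{S}_{M'}(\psi_*L)$. If $\supp L_1\cap J^-(\supp L_3)=\emptyset$, then
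\[
\mathcal{S}_M(L_1+L_2+L_3)=\mathcal{S}_M(L_1+L_2)\,\mathcal{S}_M(L_2)^*\,\mathcal{S}_M(L_2+L_3).
\]
\end{proposition}
\begin{proof*}
Independence of $\Sigma_\pm$ follows from \eqref{Eq_cocycle}. Let $B:=B(\Sigma_-,\Sigma_+)$ and $B':=B\cap J^-(\supp L)$. By \eqref{Eq_factor}, $S_\sigma(\Sigma_+,\Sigma_-)^*S^L_\sigma(\Sigma_+,\Sigma_-)$ is the limit of $S_\tau(B')^*S^L_\tau(B')$. We may choose $\Sigma_-$ such that $J^-(\supp L)\cap\Sigma_-$ lies in a relatively compact open piece $I$ of a Cauchy surface of $O$. The limit then lies in $\N(I)$ and depends only on $\sigma$ in $O$. Hence $\mathcal{S}_M(L)\in\R_\sigma(I)\subset\R(O)$. The proof of Lemma~\ref{Lem_local}, with $\Sigma=\Sigma_-$, shows that it is independent of the chart, and this implies covariance.

For the last claim take a slab $B$ that contains all three supports, and factorize each product as $S_\tau(B\setminus J^-(\supp L_3))\,S_\tau(B\cap J^-(\supp L_3))$. The left factor does not involve $L_3$ and the right one does not involve $L_1$. The identity therefore holds for every $\tau$, and hence in the limit.
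\end{proof*}

\subsection{States satisfying the modular $\ell^p$-condition}

For $\sigma\in C_0^\infty(\Cyl)$ define the wave operators
\[
\Omega_\sigma^\pm:=U_\sigma(0,\pm T)\,e^{\mp iTH_*},
\]
which are independent of $T$ when $T$ is large. Note that $\Omega_0^\pm=1$. By Proposition~\ref{Prop_gevrey},
\begin{equation}\label{Eq_moller}
\Omega_\sigma^+\G=\Omega_\sigma^-\G\qquad\text{if }\sigma\text{ is of Gevrey class }s .
\end{equation}
For a Cauchy circle $\Sigma$ and large $T$, Theorem~\ref{Thm_evolution} gives
\[
S_\sigma(\Sigma,\Sigma_0)\Omega_\sigma^\pm=S_\sigma(\Sigma,\Sigma_{\pm T})\,e^{\pm iTH_0}e^{\mp iTH_*}.
\]
Consequently, for data $F$ on $\Sigma$,
\begin{equation}\label{Eq_inout}
(\Omega_\sigma^\pm)^*\,W_\sigma(F)\,\Omega_\sigma^\pm\quad\text{depends only on the restriction of }\sigma\text{ to }J^\pm(\Sigma).
\end{equation}

We may now prove Theorem~\ref{Thm_states}.
\begin{proof*}
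Write $M=(U,g_\sigma)$ as in \eqref{Eq_normal}, with $\sigma$ of Gevrey class $s$, and let $\mathcal{C}:=U\cap\Sigma_0$. All cut-off functions below are of Gevrey class $s$.

\smallskip
\emph{The states.} Choose a function $\zeta$ on $U$ which equals $1$ for $t\ge0$ and vanishes in the past of some Cauchy surface of $U$. Then $J^-(\overline{I_0})\cap\supp\zeta$ is a compact subset of $U$ for every open $I_0\Subset\mathcal{C}$. For a function $\rho$ with compact support in $U$, define
\[
\sigma_1:=\rho\zeta\sigma,\qquad\sigma_2:=\rho\sigma ,
\]
extended by zero to $\Cyl$. Given a unit vector $\Phi\in\G$, let $\Psi:=\Omega^-_{\sigma_1}\Phi$.

By the third item of Theorem~\ref{Thm_evolution}, the state that $\Psi$ defines on $\N(I_0)$ depends only on the values of $\sigma_1$ in $J^-(\overline{I_0})$. It is therefore independent of $\rho$ once $\rho=1$ on $J^-(\overline{I_0})\cap\supp\zeta$. By \eqref{Eq_propagation}, $\A(M)$ is the inductive limit of the algebras $\N(I_0)$. We thus obtain a locally normal state $\omega_\Phi$ on $\A(M)$.

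Let $O$ be a region. If $\rho=1$ on a sufficiently large compact set, the inclusion into $\Cyl_{\sigma_2}$ is a chart for $O$, and in this chart $\omega_\Phi|_{\R(O)}$ is the vector state of $\Psi$. As $\Phi$ varies, $\Psi$ runs through a dense set of unit vectors. The finite mixtures of the $\omega_\Phi$ are hence dense in the normal states of $\R(O)$. Since finite mixtures preserve the modular $\ell^p$-condition, it remains to verify it for $\omega_\Phi$.

Because $\sigma_1=\sigma_2$ for $t\ge0$, we have $\Omega^+_{\sigma_1}=\Omega^+_{\sigma_2}$. Using \eqref{Eq_moller} twice, we find
\begin{equation}\label{Eq_regular}
\Psi\in\Omega^-_{\sigma_1}\G=\Omega^+_{\sigma_1}\G=\Omega^+_{\sigma_2}\G=\Omega^-_{\sigma_2}\G .
\end{equation}

\smallskip
\emph{Deformation to the flat cylinder.} Let $\tilde O\Subset O$. Choose $\tilde I\Subset I$ on a Cauchy circle $\Sigma$ as in \eqref{Eq_pair}, in the chart $\Cyl_{\sigma_2}$. For sufficiently small $\delta>0$ there is an open set $I'\subset\Sigma+2\delta$ such that
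\[
\tilde I\subset D(I'),\qquad I'+t\subset D(I)\quad\text{for }|t|\le\delta .
\]
Multiply $\sigma_2$ by a cut-off function which equals $1$ on $J^-(\Sigma)$ and vanishes on $J^+(\Sigma+\delta)$. Call the result $\sigma_3$, and set
\[
Y:=(\Omega^+_{\sigma_3})^*\,\Omega^-_{\sigma_3}\,(\Omega^-_{\sigma_2})^* .
\]
By \eqref{Eq_regular} and \eqref{Eq_moller} we have $Y\Psi\in\G$.

By \eqref{Eq_inout}, conjugation with $\Omega^-_{\sigma_3}(\Omega^-_{\sigma_2})^*$ maps $\R_{\sigma_2}(\tilde I)$ onto $\R_{\sigma_3}(\tilde I)$ and $\R_{\sigma_2}(I)$ onto $\R_{\sigma_3}(I)$. For the same reason, conjugation with $(\Omega^+_{\sigma_3})^*$ maps $\R_{\sigma_3}(I'+t)$ onto $\R_0(I'+t)$ when $|t|\le\delta$. The propagation property \eqref{Eq_propagation} for $\sigma_3$ and the inclusions \eqref{Eq_pair} now give
\[
Y\R(\tilde O)Y^*\subset\R_0(I'),\qquad e^{itH_*}\R_0(I')e^{-itH_*}\subset Y\R(O)Y^*\quad\text{for }|t|\le\delta .
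\]
Proposition~\ref{Prop_criterion} therefore applies to the inclusion $Y\R(\tilde O)Y^*\subset Y\R(O)Y^*$, the vector $Y\Psi$ and the Hamiltonian $H_*$, shifted by a constant. So the maps \eqref{Eq_Xi} for $\R(\tilde O)\subset\R(O)$ and $\Psi$ satisfy \eqref{Eq_decay}.

Finally, $\A(O)$ is weakly dense in $\R(O)$, so the GNS-representation in Definition~\ref{Def_lp} is the restriction of $\R(O)$ to $\overline{\R(O)\Psi}$. The algebra $\pi(\A(\tilde O))''$ is a normal quotient of $\R(\tilde O)$, and hence a direct summand of it. The maps in Definition~\ref{Def_lp} are thus restrictions of the ones just estimated, and they are $\ell^p$ for all $p>0$.
\end{proof*}

\begin{remark}
The states $\omega_\Phi$ satisfy the quantitative bound \eqref{Eq_decay}. They include the ground state and all vector states of bounded energy on the flat cylinder. They also include the in-vacuum of every Gevrey cylinder $\Cyl_\sigma$ with $\sigma=0$ in the far past, as one sees by taking $\zeta=1$ on the support of $\sigma$.
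\end{remark}

\section{Discussion}\label{Sec_discussion}

We have shown that the axioms of generally covariant quantum field theory and the modular $\ell^p$-condition are compatible with a polynomial self-interaction of any strength. On spacetimes of Gevrey class $s<2$, the locally normal states which obey the condition form a non-empty state space. It is closed under pull-backs and finite mixtures, and it is locally dense in the normal states. The condition therefore works in the interacting setting for which it was designed.

The threshold $s<2$ has a simple origin. A metric of Gevrey class $s$ creates energy $\lambda$ with an amplitude of at most $e^{-c\lambda^{1/s}}$, while the number of states below that energy is at most $e^{C\sqrt\lambda}$. Theorem~\ref{Thm_theory} needs no such assumption, and neither does the free field result of \cite{LS}, where the quasi-free structure controls all particle numbers at once. We do not know whether the $P(\phi)_2$ model has states satisfying the modular $\ell^p$-condition on every smooth spacetime.

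On spacetimes with a non-compact Cauchy surface our states are obtained by deformation from the cylinder. We have not shown that the infinite volume Minkowski vacuum is among them. Nor have we addressed the question of \cite{LS} whether the modular $\ell^p$-condition by itself forces local quasi-equivalence, because our local algebras come with a preferred class of normal states.

Propositions~\ref{Prop_criterion} and \ref{Prop_gevrey} use nothing about the model beyond form bounds and the growth of the spectrum. The construction of the theory, on the other hand, depends on two features of two dimensions: conformal flatness, and the fact that the interaction is an operator on Fock space. An interacting generally covariant model in higher dimensions will need new ideas.

\end{document}
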